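\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs}
\usepackage{yhmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Dcap}{\wideparen{\mathcal{D}}}
\newcommand{\Ddag}{\mathcal{D}^{\dagger}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\cA}{\mathcal{A}}
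\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bW}{\mathbb{W}}

\begin{document}
\title[Frobenius direct images and $\Dcap$-modules]{Frobenius direct images and arithmetic $\mathcal{D}$-modules as coadmissible $\Dcap$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fX$ be a smooth formal scheme over the Witt vectors of a perfect field, with generic fibre $X$ and a lift $\varphi$ of Frobenius. We prove that Berthelot's category of coherent arithmetic $\mathcal{D}$-modules with Frobenius structure on $\fX$ is equivalent to the category of coadmissible $\Dcap_X$-modules $\cM$, in the sense of Ardakov--Wadsley, equipped with an isomorphism $\varphi_+\cM\cong \cM$. The equivalence matches holonomic with weakly holonomic modules and preserves de Rham cohomology. In particular, every smooth subvariety of projective space in characteristic $p$, liftable or not, lifts to characteristic zero as a $\Dcap$-module.

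The lift of a hyperplane has infinite support which, on a dense open part, contains no analytic curve. It follows that in dimension at least two, coadmissible $\Dcap$-modules cannot have characteristic varieties which are analytic subsets of the cotangent bundle and satisfy Bernstein's inequality.
\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be a perfect field of characteristic $p$, let $W=W(k)$ and $K=W[1/p]$. Let $\fX$ be a smooth, separated, quasi-compact formal $W$-scheme of pure relative dimension $d$, with special fibre $X_k$ and rigid analytic generic fibre $X$.

Two theories of $p$-adic differential operators are attached to this situation. Berthelot's sheaf $\Ddag=\Ddag_{\fX,\mathbb{Q}}$ provides coefficients for the $p$-adic cohomology of $X_k$ (see \cite{Ber1}, \cite{Ber2}, \cite{BerIntro}). Its main objects are the \emph{coherent $F$-$\Ddag$-modules}, i.e. coherent modules with a Frobenius structure, and their category depends only on $X_k$. The sheaf $\Dcap_X$ of Ardakov--Wadsley (see \cite{AW}, \cite{Bode}) depends only on $X$, and its main objects are the \emph{coadmissible} modules. The operators in $\Dcap_X$ obey a much stronger convergence condition than those in $\Ddag$, so there is an extension of scalars
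\begin{equation*}
\Psi:\{\text{coadmissible }\Dcap_X\text{-modules}\}\to\{\text{coherent }\Ddag\text{-modules}\}.
\end{equation*}
This functor loses a great deal. For instance, it kills the connection with solution $e^{x/p}$ on the unit disc.

We show that the loss disappears in the presence of Frobenius. Fix $q=p^s$ with $s\geq 1$, and suppose that $\varphi:\fX\to\fX$ lifts the absolute $q$-power Frobenius of $X_k$. Such a lift exists if $\fX$ is affine or a projective space. A \textbf{coadmissible $\varphi$-module} is a coadmissible $\Dcap_X$-module $\cM$ together with an isomorphism $\varphi_+\cM\to\cM$, where $\varphi_+$ is the $\Dcap$-module direct image.

\begin{theorem}
\label{Main}
The functor $\Psi$ induces an equivalence of abelian categories
\begin{equation*}
\{\text{coadmissible $\varphi$-modules on $X$}\}\ \cong\ \{\text{coherent $F$-$\Ddag$-modules on $\fX$}\}.
\end{equation*}
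Let $\Lambda$ be its quasi-inverse. For a coherent $F$-$\Ddag$-module $\cN$, the following holds:
\begin{enumerate}[(i)]
\item $\Lambda\cN$ is weakly holonomic in the sense of \cite{ABW} if and only if $\cN$ is holonomic.
\item $\mathbb{H}^i(X,\DR\Lambda\cN)\cong\mathbb{H}^i(\fX,\DR\cN)$ for every $i$.
\item Suppose that $\cN$ is supported on the closed subset $Z\subseteq X_k$, and let $[Z]_{|p|}$ be the closed tube of radius $|p|$ around $Z$ in the Berkovich space of $X$. Then $\Lambda\cN$ vanishes on every affinoid subdomain which is disjoint from
\begin{equation*}
\Omega_Z=\bigcap_{n\geq 0}\varphi^n\left([Z]_{|p|}\right).
\end{equation*}
\end{enumerate}
\end{theorem}

We call $\Lambda\cN$ the \textbf{lift} of $\cN$. By taking $\fX$ to be projective space, with $\varphi$ raising the coordinates to the $q$th power, we reach varieties which have no lift in the usual sense.

\begin{corollary}
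\label{Projective}
Let $X=\mathbb{P}^{d,\mathrm{an}}_K$.
\begin{enumerate}[(i)]
\item Every smooth closed subvariety $Z\subseteq\mathbb{P}^d_k$ of pure dimension $e$ determines a weakly holonomic $\varphi$-module $\cM_Z$ on $X$, supported on $\Omega_Z$, with
\begin{equation*}
\mathbb{H}^i(X,\DR\cM_Z)\cong \mathrm{H}^{i+e}_{\mathrm{cris}}(Z/W)\otimes_WK.
\end{equation*}
\item Let $Y$ be a smooth closed subvariety of $\mathbb{P}^d_k$, or of the complement of a hypersurface. Then the category of overconvergent $F$-isocrystals on $Y$ embeds fully faithfully into the category of weakly holonomic $\varphi$-modules on $X$.
\end{enumerate}
\end{corollary}

Our main application concerns $\Dcap$-modules alone. In \cite{AW}, $\Dcap_X$ is introduced as a quantisation of the rigid analytic cotangent bundle $T^*X$, with coadmissible modules playing the part of coherent sheaves. One would therefore like a coadmissible module to have a characteristic variety which is a closed analytic subset of $T^*X$. The absence of such a theory is noted in the introduction of \cite{ABW}, where dimension is defined homologically instead and Bernstein's inequality is proved for that notion. The lift of a hyperplane shows that no such theory exists.

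\begin{theorem}
\label{Hyperplane}
Let $K=\mathbb{Q}_p$ and $d\geq 2$. Let $\fX$ be the open subscheme of formal affine $d$-space on which all non-zero $\mathbb{F}_p$-linear forms in $x_1,\dots,x_d$ are invertible, let $\varphi$ be given by $x_i\mapsto x_i^p$, and let $Z\subset X_k$ be defined by $x_1+\dots+x_d=1$. There is a weakly holonomic $\Dcap_X$-module $\cM$ with the following properties:
\begin{enumerate}[(i)]
\item $\cM$ is non-zero on the generic fibre of each open $\fU\subseteq\fX$ which meets $Z$.
\item $\cM$ vanishes on each affinoid subdomain disjoint from $\Omega_Z$, and every analytic map from a disc to $X$ with image in $\Omega_Z$ is constant.
\item If $p$ is odd, then $\cM$ is a simple coadmissible module, and $\cM(U)\neq 0$ for each affinoid subdomain $U$ which meets $\Omega_Z$.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{NoGo}
For this module $\cM$, there is no closed analytic subset $V\subseteq T^*X$ such that, for all affinoid subdomains $U\subseteq X$, the set $V\cap T^*U$ is empty when $\cM(U)=0$ and has dimension at least $d$ when $\cM(U)\neq 0$.
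\end{corollary}

The Corollary does not exclude invariants of other kinds, such as those which Hallopeau \cite{Hallopeau} defines on formal models of curves.

The main tool in our proofs is the transfer bimodule of $\varphi$. The Banach completions defining the two theories fit into a single chain
\begin{equation*}
\Dcap_X\to\dots\to\cE_2\to\cE_1\to\cE_0\to\cE_{-1}\to\cE_{-2}\to\dots\to\Ddag,
\end{equation*}
where $\cE_n=\widehat{U(p^n\cT)}_K$ for $n\geq 0$ and $\cE_n=\widehat{\mathcal{D}}^{(-ns)}_{\mathbb{Q}}$ for $n\leq 0$. For every $n$, $\varphi^*\cE_n$ is an $(\cE_{n-1},\cE_n)$-bimodule, so that taking the direct image moves a module one step towards $\Dcap_X$. For $n\leq 0$ this bimodule is invertible, by Berthelot's Frobenius descent. For $n\geq 1$ it is not invertible in general, and we prove the following substitute.

\begin{proposition}
\label{FlatIntro}
For every $n\in\mathbb{Z}$, both $\varphi^*\cE_n$ and its $\cE_n$-linear dual are flat over $\cE_{n-1}$.
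\end{proposition}

No assumption is made on the ramification of $\varphi$ on $X$. Once the direct image is seen to shift the chain, the bare equivalence of categories in Theorem \ref{Main} has a short proof. Proposition \ref{FlatIntro} is what makes $\varphi_+$ and $\Lambda$ exact and gives control over holonomicity.

The principle that a Frobenius structure improves convergence goes back to Dwork. The part of our equivalence which takes place between $\cE_0$ and $\Ddag$ is due to Berthelot \cite[Th\'eor\`eme 4.5.4]{Ber2}, and our argument continues his to the other half of the chain. The rings $\cE_n$ for $n>0$ were studied as arithmetic differential operators by Shiho \cite{Shiho}, who showed that Frobenius pullback changes their level, and by Huyghe--Schmidt--Strauch \cite{HSS}.

The closest recent result is due to Qin \cite{Qin}. He compares arithmetic $\mathcal{D}$-modules with sheaves on the Hyodo--Kato stack of \cite{ABLRS}, which is informally the analytic de Rham stack of $\varprojlim_\varphi X$ modulo $\varphi$. Using the contracting property of Frobenius, he obtains an equivalence for perfect complexes, which correspond to overconvergent $F$-isocrystals, and a full embedding for general solid modules with Frobenius structure. Theorem \ref{Main} is in the same spirit, but it treats all coherent modules, shows that their lifts are coadmissible, and shows that coadmissibility characterizes the lifts. We neither use stacks nor attempt a formal comparison with \cite{Qin}.

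The paper is organized as follows. Section 2 introduces the transfer bimodules and proves Proposition \ref{FlatIntro}. Section 3 proves Theorem \ref{Main} and Corollary \ref{Projective}. Section 4 studies the lift of a hyperplane.

\subsection*{Notation}
Modules are right modules unless stated otherwise. If $V$ is a Banach space, then $V\langle\eta\rangle=V\langle\eta_1,\dots,\eta_d\rangle$ is the space of series $\sum v_\alpha\eta^\alpha$ with $v_\alpha\to 0$, with the Gauss norm. A finitely generated module over a Noetherian Banach algebra has a canonical Banach topology, for which submodules are closed and linear maps are continuous and strict (see \cite[Proposition 2.1]{ST}).

The morphism $\varphi$ is finite, locally free, the identity on the space underlying $\fX$, and semilinear for an automorphism of $W$. For an affine open $\fU=\Spf\cA$, we write $A=\cA[1/p]$ and denote by $\phi$ the endomorphism of $\cA$ or $A$ induced by $\varphi$.

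We call $\fU$ \textbf{small} if there is a finite \'etale map $W\langle x_1,\dots,x_d\rangle\to\cA$. We then write $\partial_i=\partial/\partial x_i$ and $g_j=\phi(x_j)$, so that
\begin{equation}
\label{congruence}
g_j\equiv x_j^q\pmod p,\qquad J_{ij}:=p^{-1}\partial_i(g_j)\in\cA.
\end{equation}
By \cite[Proposition 5.2.1]{Achinger}, an affine $k$-scheme with an \'etale map to $\mathbb{A}^d_k$ also has a finite \'etale map to $\mathbb{A}^d_k$. Hence small opens cover $\fX$, and an affine open inside a small one is small.

\section{Transfer bimodules and flatness}

\subsection{Definitions and basic properties}
For $n\geq 0$, let $\cE_n^\circ$ be the $p$-adic completion of the enveloping algebra $U(p^n\cT)$, where $\cT$ is the tangent sheaf of $\fX$, and let $\cE_n=\cE_n^\circ[1/p]$. For $n\leq 0$, let $\cE_n$ be Berthelot's sheaf $\widehat{\mathcal{D}}^{(m)}_{\fX,\mathbb{Q}}$ of level $m=-ns$. The two definitions agree for $n=0$.

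Sections over a given affine open $\fU=\Spf\cA$ will be denoted by the corresponding roman letters. Thus for $\fU$ small and $n\geq 0$,
\begin{equation*}
E_n=\Big\{\sum_\alpha a_\alpha(p^n\partial)^\alpha:\ a_\alpha\in A,\ a_\alpha\to 0\Big\}.
\end{equation*}
Let $\cC_n$ be the category of coherent $\cE_n$-modules, and let
\begin{equation*}
B_n=-\otimes_{\cE_n}\cE_{n-1}:\ \cC_n\to\cC_{n-1}.
\end{equation*}
Write $\cC_X$ for the category of coadmissible $\Dcap_X$-modules and $\cC^\dagger$ for the category of coherent $\Ddag$-modules. We collect the foundational results that we need.

\begin{theorem}[{see \cite[3.3--3.6]{Ber1}, \cite[sections 6--9]{AW}, \cite{Bode}, \cite{HSS}}]
\label{Foundations}
Let $\fU\subseteq\fX$ be an affine open.
\begin{enumerate}[(i)]
\item Each $E_n$ is a Noetherian Banach algebra in which the operators of finite order are dense, and $E_n\to E_{n-1}$ is flat on both sides. Taking sections identifies coherent $\cE_n$-modules on $\fU$ with finitely generated $E_n$-modules.
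\item $\Dcap_X(\fU_K)=\varprojlim_{n\to\infty} E_n$, and $\cC_X$ is the inverse limit of the categories $\cC_n$ along the $B_n$. Coadmissible modules have no higher cohomology on affinoids.
\item $\Ddag(\fU)=\varinjlim_{n\to-\infty}E_n$, and $\cC^\dagger$ is the direct limit of the categories $\cC_n$ along the $B_n$. Coherent $\Ddag$-modules have no higher cohomology on $\fU$.
\end{enumerate}
\end{theorem}

We may therefore regard $\cM\in\cC_X$ as a family $(\cM_n)_{n\in\mathbb{Z}}$ with $\cM_n\in\cC_n$ and isomorphisms $B_n\cM_n\cong\cM_{n-1}$. Then $\cM(\fU_K)=\varprojlim M_n$, and
\begin{equation*}
\Psi\cM=\varinjlim_{n\to-\infty}\cM_n=\cM_0\otimes_{\cE_0}\Ddag.
\end{equation*}

\begin{definition}
The $n$th \textbf{transfer bimodule} is $\cP_n=\varphi^*\cE_n$. Its sections over an affine open are $P_n=A\otimes_{\phi,A}E_n$.
\end{definition}

As a right $E_n$-module, $P_n$ is finitely generated projective. Operators of finite order act on the left by the chain rule, which on a small open reads
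\begin{equation}
\label{chain}
\partial_i\cdot(a\otimes D)=\partial_i(a)\otimes D+\sum_j a\,\partial_i(g_j)\otimes\partial_jD.
\end{equation}
We put $P_n^\vee=\Hom_{E_n}(P_n,E_n)$.

\begin{theorem}[{Frobenius descent, see \cite[2.3--2.5, 4.1, 4.2]{Ber2}}]
\label{Descent}
For $n\leq 0$, the action (\ref{chain}) extends continuously to $E_{n-1}$ and induces an isomorphism $E_{n-1}\cong\End_{E_n}(P_n)$, so that $P_n$ is an invertible bimodule. The functor
\begin{equation*}
F_+=-\otimes_{\Ddag}\varphi^*\Ddag
\end{equation*}
is an autoequivalence of $\cC^\dagger$. It is quasi-inverse to the functor which corresponds to Frobenius pullback $F^*$ under side-changing.
\end{theorem}

After side-changing, a coherent $F$-$\Ddag$-module is thus the same as an object $\cN\in\cC^\dagger$ with an isomorphism $F_+\cN\to\cN$. We use this description throughout.

\begin{lemma}
\label{Shift}
For every $n\in\mathbb{Z}$, the action (\ref{chain}) extends uniquely to a continuous left action of $\cE_{n-1}$ on $\cP_n$. The natural map $\cP_n\otimes_{\cE_n}\cE_{n-1}\to\cP_{n-1}$ is an isomorphism of $\cE_{n-1}$-bimodules.
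\end{lemma}
\begin{proof}
Uniqueness follows from density, so we may work on a small open. Existence for $n\leq 0$ is part of Theorem \ref{Descent}. For $n\geq 1$, (\ref{congruence}) and (\ref{chain}) give
\begin{equation}
\label{shiftformula}
p^{n-1}\partial_i\cdot(a\otimes D)=p^{n-1}\partial_i(a)\otimes D+\sum_jaJ_{ij}\otimes p^n\partial_jD.
\end{equation}
So $U(p^{n-1}\cT)$ preserves the $p$-adically complete lattice $\cA\otimes_{\phi,\cA}E_n^\circ$, and its action extends to $E_{n-1}^\circ$.

The natural map is visibly an isomorphism of right modules. It is left $E_{n-1}$-linear because $P_n\to P_{n-1}$ is continuous and commutes with operators of finite order.
\end{proof}

\subsection{A lemma on Tate--Weyl algebras}
Fix $n\geq 1$. For $0\leq r\leq d$, let $\bW_r^\circ$ be the $p$-adic completion of the $W$-algebra with generators
\begin{equation*}
x_i,\ \xi_i\quad(1\leq i\leq r),\qquad y_j,\ \eta_j\quad(1\leq j\leq d),
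\end{equation*}
all of which commute except that $[\xi_i,x_i]=p^{n-1}$ and $[\eta_j,y_j]=p^n$. Its reduction modulo $p$ is Noetherian, so $\bW_r=\bW_r^\circ[1/p]$ is a Noetherian Banach algebra. A \textbf{lattice} in a $\bW_r$-module is a finitely generated $\bW_r^\circ$-submodule which spans it over $K$.

\begin{lemma}
\label{Weyl}
Let $r\geq 1$, and let $Q$ be a $\bW_r$-module with a lattice $Q^\circ$ such that $Q^\circ(x_r^q-y_r)\subseteq pQ^\circ$. Then the following holds:
\begin{enumerate}[(i)]
\item $Q^\circ/Q^\circ\xi_r$ is finitely generated over $\bW_{r-1}^\circ$.
\item $\xi_r$ acts injectively on $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $x=x_r$, $\xi=\xi_r$, $y=y_r$. Note that $y\in\bW_{r-1}^\circ$, and that $x$ and $\xi$ commute with $\bW_{r-1}$.

(i) Let $m_1,\dots,m_c$ generate $Q^\circ$. Then $Q^\circ/p$ is spanned by elements $m_ax^lw\xi^{l'}$ with $w\in\bW_{r-1}^\circ$. Since $x^q$ and $y$ act in the same way on $Q^\circ/p$, the elements with $l<q$ suffice. Hence the $W$-linear map
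\begin{equation*}
(\bW_{r-1}^\circ)^{cq}\oplus Q^\circ\to Q^\circ,\qquad ((w_{al}),v)\mapsto\sum_{a}\sum_{l<q}m_ax^lw_{al}+v\xi
\end{equation*}
is surjective modulo $p$. Both sides are $p$-adically complete, so it is surjective.

(ii) Suppose that $m\xi=0$. Then $m\bW_r$ is a quotient of
\begin{equation*}
\bW_r/\xi\bW_r=\bW_{r-1}\langle x\rangle,
\end{equation*}
a module on which $\xi$ acts as $-p^{n-1}d/dx$. Let $I$ be the kernel of the quotient map. It is a closed submodule.

Let $v=\sum w_lx^l\in I$. The elements
\begin{equation*}
v^{[j]}=\frac{1}{j!}\frac{d^jv}{dx^j}=\sum_{l\geq j}\binom{l}{j}w_lx^{l-j}
\end{equation*}
lie in $I$ and tend to zero as $j\to\infty$. Therefore $w_0=\sum_jv^{[j]}(-x)^j$ lies in $I$. Applying this to $v^{[l]}$ shows that $w_l\in I$ for each $l$. Thus $I=I_0\langle x\rangle$ with $I_0=I\cap\bW_{r-1}$, and
\begin{equation*}
m\bW_r\cong(\bW_{r-1}/I_0)\langle x\rangle
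\end{equation*}
as Banach modules.

On the right hand side, $x^q-y$ acts isometrically. Indeed, if $l$ is the last index at which the coefficients of a non-zero series $\sum u_lx^l$ attain their maximal norm, then the product has the coefficient $u_l-u_{l+q}y$, of norm $|u_l|$, in degree $l+q$. On the other hand, $m(x^q-y)^j\to 0$ in $Q$ by assumption, and hence also in $m\bW_r$, since the inclusion is strict. So $m=0$.
\end{proof}

\subsection{Flatness}
We now work on a small open. For $n\leq 0$ the bimodules $P_n$ and $P_n^\vee$ are invertible, hence projective over $E_{n-1}$, so the content of the next two results lies in the case $n\geq 1$.

\begin{theorem}
\label{Flat}
$P_n$ is a flat left $E_{n-1}$-module.
\end{theorem}
\begin{proof}
Let $n\geq 1$ and write $E=E_{n-1}$. We first resolve $P_n$ by a Koszul complex.

Let $E\langle\eta\rangle$ be the Tate algebra over $E$ in central variables $\eta_1,\dots,\eta_d$. It acts on $P_n$ on the left if we let $\eta_j$ act as right multiplication by $p^n\partial_j$, and $a\eta^\alpha\mapsto a\otimes(p^n\partial)^\alpha$ identifies $A\langle\eta\rangle$ with $P_n$. Put
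\begin{equation*}
\xi_i=p^{n-1}\partial_i-\sum_jJ_{ij}\eta_j\in E^\circ\langle\eta\rangle.
\end{equation*}
These elements kill $1\otimes1$ by (\ref{shiftformula}), and they commute because $\partial_i(J_{lj})=\partial_l(J_{ij})$.

The monomials $\eta^\alpha\xi^\beta$ form a left $\cA$-basis of $U(p^{n-1}\cT)[\eta]$, as one sees by filtering by the degree in $\partial$. So every element of $E\langle\eta\rangle$ is uniquely of the form $\sum a_{\alpha\beta}\eta^\alpha\xi^\beta$ with $a_{\alpha\beta}\to0$ in $A$. It follows that the Koszul complex of right multiplication by $\xi_1,\dots,\xi_d$ on $E\langle\eta\rangle$ is a resolution of the left $E$-module $P_n$.

The functor $N\mapsto N\langle\eta\rangle$ is exact on finitely generated $E$-modules, since all maps between them are strict. Using a finite presentation, we get $N\otimes_EE\langle\eta\rangle=N\langle\eta\rangle$, so $E\langle\eta\rangle$ is flat over $E$. Thus $\Tor_\bullet^E(N,P_n)$ is the Koszul homology of $\xi_1,\dots,\xi_d$ acting on $Q=N\langle\eta\rangle$. It suffices to prove that $\xi_d,\dots,\xi_1$ is a regular sequence on $Q$ for every finitely generated $N$.

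We make $Q$ into a $\bW_d$-module. The generators $x_i$, $\xi_i$, $\eta_j$ act as the elements of $E\langle\eta\rangle$ with these names, and we set
\begin{equation*}
v\cdot y_j=vg_j+p^n\frac{\partial v}{\partial\eta_j}.
\end{equation*}
The operators $y_j$ commute with each other, and for $D\in E\langle\eta\rangle$ we have
\begin{equation*}
(vD)\cdot y_j-(v\cdot y_j)D=v\Big([D,g_j]+p^n\frac{\partial D}{\partial\eta_j}\Big).
\end{equation*}
The term in brackets is $0$ for $D=x_i$, is $p^n\delta_{ij}$ for $D=\eta_i$, and is $p^{n-1}\partial_i(g_j)-p^nJ_{ij}=0$ for $D=\xi_i$. The remaining relations of $\bW_d$ hold already in $E\langle\eta\rangle$.

Let $N^\circ$ be a finitely generated $E^\circ$-submodule spanning $N$. Then $Q^\circ=N^\circ\langle\eta\rangle$ is $p$-adically complete and stable under all the generators, so it is a $\bW_d^\circ$-module. Its reduction is finitely generated over $(E^\circ/p)[\eta]$. This ring is spanned over $k$ by the elements $a_lx^\gamma\eta^\alpha\xi^\beta$, where the $a_l$ are finitely many generators of $\cA/p$ over $k[x_1,\dots,x_d]$. So $Q^\circ/p$ is finitely generated over $\bW_d^\circ$, and by completeness $Q^\circ$ is a lattice. Finally, (\ref{congruence}) and $n\geq 1$ give
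\begin{equation}
\label{graph}
Q^\circ(x_i^q-y_i)\subseteq pQ^\circ\quad\text{for all }i.
\end{equation}

Set $Q_d=Q$ and $Q_{r-1}=Q_r/Q_r\xi_r$. By Lemma \ref{Weyl}.(i) and descending induction, the image of $Q^\circ$ is a lattice in the $\bW_r$-module $Q_r$, and it satisfies (\ref{graph}) for $i\leq r$. By Lemma \ref{Weyl}.(ii), $\xi_r$ is injective on $Q_r$ for each $r\geq 1$, as required.
\end{proof}

\begin{corollary}
\label{DualFlat}
$P_n^\vee$ is a flat right $E_{n-1}$-module.
\end{corollary}
\begin{proof}
Let $n\geq 1$. Let $D\mapsto D^t$ be the continuous anti-automorphism of $E_n$ and of $E_{n-1}$ which fixes $A$ and sends $\partial_i$ to $-\partial_i$. We will show that $P_n^\vee$ is obtained from $P_n$ by changing sides via $t$.

Let $\Tr$ be the trace map on differential forms for the finite flat morphism $\varphi$ of smooth rigid spaces. With $dx=dx_1\wedge\dots\wedge dx_d$, define $\tau:A\to A$ by $\Tr(a\,dx)=\tau(a)\,dx$. Then $\tau(\phi(b)a)=b\tau(a)$, and by duality for finite morphisms (see \cite[III.6--III.8]{RD}), $(a,b)\mapsto\tau(ab)$ is a perfect pairing on $A$, viewed as an $A$-module via $\phi$. The trace commutes with the exterior derivative, as can be checked on the dense open set over which $\varphi$ is \'etale. Applying this to the contraction of $c\,dx$ with $\partial_i$ gives
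\begin{equation}
\label{trace}
\tau(\partial_i(c))=\sum_j\partial_j\big(\tau(c\,\partial_i(g_j))\big)\quad\text{for all }c\in A.
\end{equation}

Define a pairing $P_n\times P_n\to E_n$ by
\begin{equation*}
\langle a\otimes D,\ b\otimes D'\rangle=D^t\,\tau(ab)\,D'.
\end{equation*}
By perfectness, $u\mapsto\langle u,-\rangle$ is a bijection $P_n\to P_n^\vee$. For $u=a\otimes1$ and $v=b\otimes1$, (\ref{chain}) yields
\begin{equation*}
\langle\partial_iu,v\rangle+\langle u,\partial_iv\rangle=\tau(\partial_i(ab))-\sum_j\big[\partial_j,\tau(ab\,\partial_i(g_j))\big],
\end{equation*}
which vanishes by (\ref{trace}). The same then holds for all $u$ and $v$, and by continuity $\langle Du,v\rangle=\langle u,D^tv\rangle$ for all $D\in E_{n-1}$. The claim now follows from Theorem \ref{Flat}.
\end{proof}

This proves Proposition \ref{FlatIntro}.

\begin{corollary}
\label{ExtFormula}
For a finitely generated $E_{n-1}$-module $N$ and any $i\geq 0$,
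\begin{equation*}
\Ext^i_{E_n}(N\otimes_{E_{n-1}}P_n,E_n)\cong P_n^\vee\otimes_{E_{n-1}}\Ext^i_{E_{n-1}}(N,E_{n-1}).
\end{equation*}
\end{corollary}
\begin{proof}
Let $L_\bullet\to N$ be a resolution by free modules of finite rank. By Theorem \ref{Flat}, $L_\bullet\otimes P_n$ is a projective resolution of $N\otimes P_n$. Its $E_n$-linear dual is $P_n^\vee\otimes_{E_{n-1}}\Hom_{E_{n-1}}(L_\bullet,E_{n-1})$, and we conclude by Corollary \ref{DualFlat}.
\end{proof}

\section{Coadmissible $\varphi$-modules and the lifting functor}

\subsection{The equivalence}
By Lemma \ref{Shift}, we can define functors
\begin{equation*}
T_n=-\otimes_{\cE_{n-1}}\cP_n:\ \cC_{n-1}\to\cC_n,\qquad \varphi_n=-\otimes_{\cE_n}\cP_n:\ \cC_n\to\cC_n.
\end{equation*}
They preserve coherence because $\cP_n$ is locally free of finite rank over $\cE_n$. The same lemma gives natural isomorphisms
\begin{equation}
\label{factor}
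\varphi_n\cong T_nB_n,\qquad\varphi_{n-1}\cong B_nT_n,
\end{equation}
and hence $B_n\varphi_n\cong B_nT_nB_n\cong\varphi_{n-1}B_n$. So the $\varphi_n$ induce an endofunctor of the direct limit $\cC^\dagger$ and one of the inverse limit $\cC_X$. The former is $F_+$, since $\varphi^*\Ddag=\varinjlim\cP_n$.

\begin{definition}
The \textbf{direct image} $\varphi_+:\cC_X\to\cC_X$ is given by
\begin{equation*}
(\varphi_+\cM)_n=\varphi_n\cM_n\cong T_n\cM_{n-1}.
\end{equation*}
\end{definition}

This is the usual formula for a direct image along a finite morphism. If $U$ is the generic fibre of an affine open, then $\varphi^{-1}(U)=U$, and in the notation of \cite[section 7]{AW} we have
\begin{equation*}
(\varphi_+\cM)(U)=\cM(U)\,\wideparen{\otimes}_{\Dcap(U)}\big(A\otimes_{\phi,A}\Dcap(U)\big).
\end{equation*}
By Theorem \ref{Flat}, the functors $T_n$, $\varphi_n$ and $\varphi_+$ are exact.

For an endofunctor $G$ of a category $\cC$, let $\cC^G$ be the category of pairs $(M,\theta)$, where $\theta:GM\to M$ is an isomorphism.

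\begin{lemma}
\label{Rolling}
Let $B:\cC\to\cC'$ and $T:\cC'\to\cC$ be functors. Then $(M,\theta)\mapsto(BM,B\theta)$ is an equivalence $\cC^{TB}\to(\cC')^{BT}$, with quasi-inverse $(N,\psi)\mapsto(TN,T\psi)$.
\end{lemma}
\begin{proof}
One composite sends $(M,\theta)$ to $(TBM,TB\theta)$, and $\theta$ is a natural isomorphism from this object to $(M,\theta)$. The other composite is treated symmetrically.
\end{proof}

\begin{theorem}
\label{Equivalence}
For every $n\in\mathbb{Z}$, extension of scalars gives equivalences of abelian categories
\begin{equation*}
\cC_X^{\varphi_+}\longrightarrow\cC_n^{\varphi_n}\longrightarrow(\cC^\dagger)^{F_+}.
\end{equation*}
In each of them, kernels and cokernels are those of the underlying modules. If $\cM$ is a coadmissible $\varphi$-module, then
\begin{equation}
\label{liftformula}
\cM_n\cong T_n\cdots T_1\cM_0\cong\cM_0\otimes_{\cE_0}(\varphi^n)^*\cE_n\quad\text{for }n\geq 0.
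\end{equation}
\end{theorem}
\begin{proof}
By (\ref{factor}) and Lemma \ref{Rolling}, each $B_n$ induces an equivalence $\cC_n^{\varphi_n}\to\cC_{n-1}^{\varphi_{n-1}}$.

An isomorphism $\varphi_+\cM\to\cM$ is a compatible family of isomorphisms $\varphi_n\cM_n\to\cM_n$. So $\cC_X^{\varphi_+}$ is the inverse limit of the categories $\cC_n^{\varphi_n}$. By Theorem \ref{Foundations}.(iii), any object, morphism or equality of morphisms in $\cC^\dagger$ comes from some $\cC_n$. Applying this to an isomorphism $F_+\cN\to\cN$ and its inverse, and to morphisms compatible with such isomorphisms, shows that $(\cC^\dagger)^{F_+}$ is the direct limit of the categories $\cC_n^{\varphi_n}$. All transition functors are equivalences, so both limits are equivalent to each term.

The statement about kernels and cokernels follows from the exactness of $\varphi_+$, $\varphi_n$ and $F_+$. Finally, $\cM_n\cong(\varphi_+\cM)_n\cong T_n\cM_{n-1}$, and (\ref{liftformula}) follows by induction.
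\end{proof}

This establishes the equivalence in Theorem \ref{Main}. As $\Psi$ commutes with restriction to open subschemes of $\fX$, so does its quasi-inverse $\Lambda$. Given a coherent $F$-$\Ddag$-module $\cN$, we write $\cN_n=(\Lambda\cN)_n$.

The lift can be pictured as the limit of the iterated direct images of any coadmissible model, whether or not this model carries a Frobenius structure.

\begin{proposition}
\label{Limit}
Let $\cN$ be a coherent $F$-$\Ddag$-module, and let $\cL\in\cC_X$ satisfy $\Psi\cL\cong\cN$ in $\cC^\dagger$. Then there is an integer $c\geq 0$ such that $(\varphi_+^j\cL)_n\cong\cN_n$ whenever $n\geq 0$ and $j\geq n+c$.
\end{proposition}
\begin{proof}
By Theorem \ref{Foundations}.(iii), there is $c\geq 0$ with $\cL_m\cong\cN_m$ for all $m\leq -c$. Then
\begin{equation*}
(\varphi_+^j\cL)_n\cong T_n\cdots T_{n-j+1}\cL_{n-j}\cong T_n\cdots T_{n-j+1}\cN_{n-j}\cong\cN_n.\qedhere
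\end{equation*}
\end{proof}

Unlike $F_+$, the functor $\varphi_+$ is not inverse to pullback, so the lift of a convergent $F$-isocrystal is usually larger than the associated connection on $X$. For example, let $\fX$ be the formal torus of rank one over $\mathbb{Z}_p$ with $\varphi(x)=x^p$, and let $\cN$ be the constant module. Then $\cN_n$ is the sum of the Kummer connections $x^a$ with $a\in p^{-n}\mathbb{Z}/\mathbb{Z}$, and $\Lambda\cN$ has infinite rank.

\subsection{Holonomicity and de Rham cohomology}
By \cite[III.4.2]{Virrion}, a coherent $F$-$\Ddag$-module $\cN$ is holonomic if and only if $\mathcal{E}xt^i(\cN,\Ddag)=0$ for all $i\neq d$. A coadmissible module $\cM$ is weakly holonomic if $\mathcal{E}xt^i(\cM,\Dcap_X)=0$ for $i<d$. The vanishing for $i>d$ is automatic, by the Auslander condition and Bernstein's inequality \cite[Theorem A]{ABW}. All these sheaves are determined by the corresponding Ext groups on small opens, so Theorem \ref{Main}.(i) is a consequence of the next result.

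\begin{proposition}
\label{ExtVanishing}
Let $\cM$ be a coadmissible $\varphi$-module, $\cN=\Psi\cM$, and let $\fU$ be a small open with generic fibre $U$. For each $i$,
\begin{equation*}
\Ext^i_{\Dcap(U)}(\cM(U),\Dcap(U))=0\iff\Ext^i_{\Ddag(\fU)}(\cN(\fU),\Ddag(\fU))=0.
\end{equation*}
\end{proposition}
\begin{proof}
Let $H_n=\Ext^i_{E_n}(M_n,E_n)$, a finitely generated left $E_n$-module. By flat base change and Corollary \ref{ExtFormula},
\begin{equation*}
H_{n-1}\cong E_{n-1}\otimes_{E_n}H_n,\qquad H_n\cong P_n^\vee\otimes_{E_{n-1}}H_{n-1}.
\end{equation*}
So if one $H_n$ vanishes, they all do.

By \cite[Lemma 8.4]{ST}, the first group in the statement is the coadmissible module defined by the $H_n$, so it vanishes if and only if all $H_n$ do. The second group is $\varinjlim H_n$. By finite generation, it vanishes if and only if some $H_n$ does.
\end{proof}

For a right module $\cM$ over any of our sheaves of operators, the de Rham complex is
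\begin{equation*}
\DR\cM=\big[\cM\otimes_{\cO}{\textstyle\bigwedge^d}\cT\to\dots\to\cM\otimes_{\cO}\cT\to\cM\big],
\end{equation*}
placed in degrees $-d,\dots,0$. On a small open it is the Koszul complex of $\partial_1,\dots,\partial_d$. Theorem \ref{Main}.(ii) holds without any Frobenius structure.

\begin{proposition}
\label{deRham}
For $\cM\in\cC_X$, there are natural isomorphisms
\begin{equation*}
\mathbb{H}^i(X,\DR\cM)\cong\mathbb{H}^i(\fX,\DR\Psi\cM).
\end{equation*}
\end{proposition}
\begin{proof}
Cover $\fX$ by finitely many small opens. Their intersections are small, and by Theorem \ref{Foundations} both sides are computed by the resulting \v{C}ech double complexes. So it suffices to show that
\begin{equation*}
\varprojlim\DR M_n\to\varinjlim\DR M_n
\end{equation*}
is a quasi-isomorphism on each small open.

For every $n$, $\DR E_n$ is a free resolution of the left module $A$, via $D\mapsto D(1)$. For $n\geq 0$ this is clear from the description of $E_n$ by power series. For $n<0$, exactness in negative degrees follows from flatness over $E_0$. In degree zero, the left ideal $\sum E_n\partial_i$ is both closed and dense in the kernel of $D\mapsto D(1)$.

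Hence $\DR E_n\to\DR E_{n-1}$ is a quasi-isomorphism of bounded complexes of flat left $E_n$-modules. Tensoring with $M_n$, we find that $\DR M_n\to\DR M_{n-1}$ is a quasi-isomorphism. Direct limits are exact, and $\varprojlim^1M_n=0$ by \cite[section 3]{ST}, so both limits are quasi-isomorphic to $\DR M_0$ by the natural maps.
\end{proof}

\subsection{Supports}
Let $Z\subseteq X_k$ be a reduced closed subscheme. Locally choose $f_1,\dots,f_c\in\cA$ lifting generators of its ideal. For $|p|\leq r<1$, the conditions $|f_i|\leq r$ are independent of this choice, and define a compact subset $[Z]_r$ of the Berkovich space of $X$. Since $\phi(f_i)\equiv f_i^q\pmod p$,
\begin{equation}
\label{contract}
\varphi([Z]_r)\subseteq[Z]_{\max(r^q,|p|)}.
\end{equation}
In particular, $\Omega_Z$ is the intersection of a decreasing sequence of compact sets.

Although we will not need it, $\Omega_Z$ has a simple description in terms of tilting \cite{Scholze}. Suppose that $k=\mathbb{F}_p$, that $\fX$ is open in affine space, and that $\varphi(x)=x^p$ in coordinates. Let $C$ be a complete algebraically closed extension of $K$. As $\varphi$ has finite fibres, a $C$-point lies in $\Omega_Z$ if and only if it has a compatible system of $p$-power roots which all reduce to points of $Z(\cO_C/p)$. Thus
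\begin{equation*}
\Omega_Z(C)=\{(z_1^\sharp,\dots,z_d^\sharp):\ z\in Z(\cO_{C^\flat})\}.
\end{equation*}

To study the lift on arbitrary affinoid subdomains, we recall the description of sections from \cite[sections 4.1 and 4.3]{Bode}. Assume that $\fX=\Spf\cA$ is small, and let $U\subseteq X$ be an affinoid subdomain. For large $n$, $\cO(U)$ has an affine formal model which contains the image of $\cA$ and is stable under $p^n\cT$. There is then a Noetherian Banach algebra $\mathscr{U}_n(U)=\cO(U)\widehat{\otimes}_AE_n$, and for $\cM\in\cC_X$, the module $\cM(U)$ is the coadmissible module defined by the $M_n\otimes_{E_n}\mathscr{U}_n(U)$. In particular, $\cM(U)=0$ if and only if these modules vanish for all large $n$.

If $\cM=\Lambda\cN$, then (\ref{liftformula}) gives
\begin{equation}
\label{sections}
M_n\otimes_{E_n}\mathscr{U}_n(U)\cong N_0\otimes_{E_0}G_n,\qquad G_n=A\otimes_{\phi^n,A}\mathscr{U}_n(U).
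\end{equation}
Here $G_n$ is a finitely generated projective $\mathscr{U}_n(U)$-module. It has continuous left actions of $E_0$ and of $A\otimes_{\phi^n,A}\cO(U)=\cO(\varphi^{-n}U)$, which agree on $A$.

\begin{proof}[Proof of Theorem \ref{Main}.(iii)]
We may assume that $\fX$ is small. As $\Lambda$ commutes with restriction, $\cN_0$ is supported on $Z$. Let $\cN_0^\circ\subset\cN_0$ be the $\cE_0^\circ$-submodule generated by a finite set of generators of $N_0$. Then $\cN_0^\circ/p$ is a quasi-coherent sheaf supported on $Z$, so each generator is killed modulo $p$ by a power of $f_i$. Since $f_i^p$ is central in $E_0^\circ/p$, there is $e\geq 1$ with
\begin{equation*}
N_0^\circ f_i^e\subseteq pN_0^\circ\quad\text{for all }i.
\end{equation*}
Thus $N_0$ is a Banach module over the affinoid algebra $A\langle f_1^e/p,\dots,f_c^e/p\rangle$ of $[Z]_r$, where $r=|p|^{1/e}$.

Let $U$ be disjoint from $\Omega_Z$. By compactness and (\ref{contract}), $\varphi^{-n}U$ is disjoint from $[Z]_r$ for all large $n$. For such $n$, the completed tensor product $N_0\widehat{\otimes}_AG_n$ is a module over
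\begin{equation*}
\cO([Z]_r)\widehat{\otimes}_A\cO(\varphi^{-n}U)=0,
\end{equation*}
so it vanishes.

Now $N_0\otimes_{E_0}G_n$ is finitely generated over $\mathscr{U}_n(U)$, and hence a Banach space. Writing $N_0$ as a quotient of a finite free module shows that the $A$-balanced map $N_0\times G_n\to N_0\otimes_{E_0}G_n$ is bounded. It therefore factors through $N_0\widehat{\otimes}_AG_n=0$. So (\ref{sections}) vanishes for all large $n$, and $(\Lambda\cN)(U)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Projective}]
For (i), let $u:Z\to\mathbb{P}^d_k$ be the inclusion. The direct image under $u$ of the constant coefficient is defined whether or not $Z$ lifts. It is a holonomic $F$-$\Ddag$-module supported on $Z$, and its $i$th de Rham cohomology group is $\mathrm{H}^{i+e}_{\mathrm{rig}}(Z/K)=\mathrm{H}^{i+e}_{\mathrm{cris}}(Z/W)\otimes K$ (see \cite[4.3, 5.3]{BerIntro}, \cite{AL}). Let $\cM_Z$ be its lift, and apply Theorem \ref{Main}.

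For (ii), Caro's specialisation functor \cite{Caro} embeds overconvergent $F$-isocrystals on $Y$ fully faithfully into $F$-$\Ddag$-modules on formal projective space. By Caro--Tsuzuki \cite{CT}, the modules in its image are overholonomic, and in particular coherent and holonomic. Compose this functor with $\Lambda$.
\end{proof}

\section{The lift of a hyperplane and characteristic varieties}
For the rest of the paper, $k=\mathbb{F}_p$, $q=p$, and $\fX=\Spf\cA$, $\varphi$ and $Z$ are as in Theorem \ref{Hyperplane}. Note that each $x_i$ is invertible on $\fX$, and that $Z$ is irreducible of dimension $d-1\geq 1$. We use the coordinates
\begin{equation*}
t_1=x_1+\dots+x_d-1,\qquad t_i=x_i\quad(i\geq 2),
\end{equation*}
and write $\delta_i=\partial/\partial t_i$. Let $\fZ\subset\fX$ be defined by $t_1=0$.

\subsection{The module $\cM$}
Put
\begin{equation*}
L=E_0/(t_1E_0+\delta_2E_0+\dots+\delta_dE_0),
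\end{equation*}
and let $\cN=L\otimes_{E_0}\Ddag$. This is the direct image of the canonical sheaf of $\fZ$, and its support is $Z$. The elements $t_1,\delta_2,\dots,\delta_d$ commute, and their symbols form a regular sequence in $\gr(E_0^\circ/p)$. The Koszul resolution therefore shows that $\Ext^i_{E_0}(L,E_0)=0$ for $i\neq d$, and by flatness the same holds for $\cN$.

It is well known that $\cN$ has a Frobenius structure. We give the calculation, as we need to identify $\cN_0$.

\begin{lemma}
\label{Structure}
$\cN$ has a Frobenius structure. If $p$ is odd, it can be chosen so that $N_0\cong L$.
\end{lemma}
\begin{proof}
Let $\varphi'$ be the Frobenius lift given by $t_i\mapsto t_i^p$, with transfer bimodule
\begin{equation*}
P'=\bigoplus_{\alpha\in\{0,\dots,p-1\}^d}t^\alpha\otimes E_0.
\end{equation*}
We compute $L\otimes_{E_0}P'=P'/(t_1P'+\delta_2P'+\dots+\delta_dP')$. The submodule $t_1P'$ is the sum of the summands with $\alpha_1\geq 1$ and of the $t^\alpha\otimes t_1E_0$ with $\alpha_1=0$. Writing $e_i$ for the $i$th unit vector, the chain rule gives
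\begin{equation*}
\delta_i\cdot(t^\alpha\otimes D)=
\begin{cases}
t^{\alpha-e_i}\otimes(\alpha_i+pt_i\delta_i)D&\text{if }\alpha_i\geq 1,\\
t^{\alpha+(p-1)e_i}\otimes p\,\delta_iD&\text{if }\alpha_i=0.
\end{cases}
\end{equation*}
In the first case $\alpha_i+pt_i\delta_i$ is a unit of $E_0$. So $\delta_iP'$ is the sum of the summands with $\alpha_i\leq p-2$ and of the $t^\alpha\otimes\delta_iE_0$ with $\alpha_i=p-1$. Only $\alpha=(0,p-1,\dots,p-1)$ contributes to the quotient, and $L\otimes_{E_0}P'\cong L$.

By \cite[2.1.5]{Ber2}, the Taylor series gives an isomorphism of bimodules $\varphi^*\widehat{\mathcal{D}}^{(m)}\cong\varphi'^*\widehat{\mathcal{D}}^{(m)}$ provided that $p$ is odd or $m\geq 1$. So for odd $p$, $L$ underlies an object of $\cC_0^{\varphi_0}$, and for any $p$, $B_0L$ underlies an object of $\cC_{-1}^{\varphi_{-1}}$. Now apply Theorem \ref{Equivalence}.
\end{proof}

We fix such a structure and set $\cM=\Lambda\cN$. By Theorem \ref{Main}, $\cM$ is weakly holonomic and vanishes on affinoid subdomains disjoint from $\Omega_Z$. Since $\Psi\cM\cong\cN$ has support $Z$, Theorem \ref{Hyperplane}.(i) holds as well.

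\subsection{The set $\Omega_Z$}
The next result completes the proof of Theorem \ref{Hyperplane}.(ii). The idea is that at successively smaller scales, $\Omega_Z$ is approximated by hyperplanes whose directions are successive Frobenius conjugates, whereas an analytic curve has the same direction at all small scales.

\begin{proposition}
\label{NoCurve}
Let $\gamma$ be an analytic map from a disc over $\mathbb{C}_p$ to $X_{\mathbb{C}_p}$ which sends all $\mathbb{C}_p$-points into $\Omega_Z$. Then $\gamma$ is constant.
\end{proposition}
\begin{proof}
Products, quotients and powers of vectors are taken coordinatewise, and $\|\cdot\|$ is the maximum norm.

Suppose that $\gamma$ is not constant. After translating and rescaling the parameter, we can assume that $\lambda=\gamma'(0)/\gamma(0)$ has norm $1$. Put $w=\gamma(0)$. There is $0<\epsilon<1$ such that
\begin{equation}
\label{tangent}
\left\|\frac{\gamma(b)}{\gamma(a)}-1-(b-a)\lambda\right\|<|b-a|\quad\text{for distinct $a$, $b$ with }|a|,|b|\leq\epsilon.
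\end{equation}

Choose $\rho\in|\mathbb{C}_p^*|$ with
\begin{equation*}
|p|^{1/(p-1)}<\rho<|p|^{1/(p(p-1))},
\end{equation*}
and put $\rho_n=|p|^{n-1}\rho^p$ for $n\geq 1$. For $r<1$, let $H(r)$ be the multiplicative group $\{1+u:|u|\leq r\}$. If $|u|\leq\rho$, then $|(1+u)^p-1-u^p|\leq|p|\rho<\rho^p$, while if $|u|>\rho$, then $|(1+u)^p-1|=|u|^p$. So the $p$th power map sends $H(\rho)$ onto $H(\rho^p)$. The latter group lies in the region where $\log$ and $\exp$ are mutually inverse isometries. It follows that the $p^n$th power map sends $H(\rho)$ onto $H(\rho_n)$, and that
\begin{equation}
\label{power}
\big|(1+u)^{p^n}-1-p^{n-1}u^p\big|<\rho_n\quad\text{for }|u|\leq\rho.
\end{equation}

Fix $n$ with $\rho_n\leq\epsilon$. The residue field of $\mathbb{C}_p$ is infinite, so there are infinitely many parameters $a$ with $|a|\leq\rho_n$ at mutual distance exactly $\rho_n$. For each of them, the definition of $\Omega_Z$ provides a point $z(a)\in X(\mathbb{C}_p)$ with
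\begin{equation*}
z(a)^{p^n}=\gamma(a),\qquad|t_1(z(a))|\leq|p|.
\end{equation*}
All $\gamma(a)$ lie in $wH(\rho_n)^d$, so the $z(a)$ lie in finitely many cosets of $H(\rho)^d$. Hence there are two of our parameters $a\neq b$ with $z(b)=z(a)(1+u)$ and $\|u\|\leq\rho$.

Comparing (\ref{tangent}) with (\ref{power}), we obtain
\begin{equation*}
\|p^{n-1}u^p-(b-a)\lambda\|<\rho_n.
\end{equation*}
So $\|u\|=\rho$. Let $\bar u\in\overline{\mathbb{F}}_p^{\,d}$ be the reduction of a scalar multiple of $u$ of norm $1$. Then $\bar u^p$ is a non-zero multiple of the reduction $\bar\lambda$. Writing $z=z(a)$, we also have
\begin{equation*}
\Big|\sum_iz_iu_i\Big|=|t_1(z(b))-t_1(z(a))|\leq|p|<\rho,
\end{equation*}
so that $\sum\bar z_i\bar u_i=0$. We raise this to the power $p^n$ and use $\bar z^{p^n}=\bar w$ to get
\begin{equation}
\label{relation}
\sum_i\bar w_i\,\bar\lambda_i^{\,p^{n-1}}=0.
\end{equation}

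This holds for all large $n$. The $\bar\lambda_i$ lie in a finite field $\mathbb{F}$, so by periodicity it holds for all $n\geq 1$. Choose $\mu\in\mathbb{F}$ such that the elements $c_i=\Tr_{\mathbb{F}/\mathbb{F}_p}(\mu\bar\lambda_i)$ are not all zero. A linear combination of the relations (\ref{relation}) gives $\sum c_i\bar w_i=0$. But non-zero $\mathbb{F}_p$-linear forms are invertible on $\fX$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{NoGo}]
Suppose that $V$ exists. A Berkovich point outside the compact set $\Omega_Z$ lies in an affinoid subdomain $U$ disjoint from $\Omega_Z$, and $\cM(U)=0$. So the projection $V\to X$ has image in $\Omega_Z$.

Let $V'$ be an irreducible component of $V$, with its reduced structure. If some $dx_i$ were non-zero at a smooth point of $V'$, then a suitable disc through this point would have non-constant image in $X$, contradicting Proposition \ref{NoCurve}. So the projection is locally constant on the smooth locus of $V'$, and by irreducibility $V'$ lies in a single fibre $T^*_xX$.

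Hence every component of dimension at least $d$ is a whole fibre. Such a component meets the zero section, which is affinoid, so there are only finitely many of them. As $Z$ is infinite, there is an affine open $\fU\subseteq\fX$ which meets $Z$ and avoids the specialisations of the base points of these fibres. Then $V\cap T^*\fU_K$ has dimension less than $d$, although $\cM(\fU_K)\neq0$ by Theorem \ref{Hyperplane}.(i).
\end{proof}

\subsection{Simplicity and the exact support}
We now assume that $p$ is odd, so that $M_0\cong L$, and prove Theorem \ref{Hyperplane}.(iii).

The vector fields $\theta_i=x_i\,\partial/\partial x_i$ form a basis of $\cT$, and $\theta_i(\phi^n(a))=\phi^n(p^n\theta_i(a))$ for $a\in A$. So for $n\geq 0$ there is a continuous ring homomorphism
\begin{equation*}
\iota_n:E_n\to E_0,\qquad a\mapsto\phi^n(a),\quad p^n\theta_i\mapsto\theta_i.
\end{equation*}
The map $a\otimes D\mapsto a\,\iota_n(D)$ is an isomorphism of $(E_0,E_n)$-bimodules from $A\otimes_{\phi^n,A}E_n$ to $E_0$. By (\ref{liftformula}), $M_n$ is therefore $L$ with scalars restricted along $\iota_n$.

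We recall from \cite[section 3]{AW13} that a finitely generated $E_n$-module $M'$, $n\geq 0$, has a characteristic variety in the special fibre. Choose a finitely generated $E_n^\circ$-lattice and a good filtration on its reduction modulo $p$, and let $\Gr M'$ be the associated graded module over $\gr(E_n^\circ/p)\cong\cO(T^*X_k)$. Its support $\Ch(M')$ is independent of the choices. By \cite[Theorem 3.3]{AW13}, for $M'\neq 0$,
\begin{equation}
\label{grade}
\dim\Ch(M')=2d-\min\{i:\Ext^i_{E_n}(M',E_n)\neq0\}.
\end{equation}
We write points of $T^*X_k$ as $(x,\eta)$, where $\eta_i$ is the symbol of $p^n\theta_i$.

\begin{lemma}
\label{Char}
For $n\geq0$, $\Ch(M_n)$ is the irreducible $d$-dimensional variety
\begin{equation*}
\{(z^{p^n},\lambda z):\ z\in Z,\ \lambda\in\mathbb{A}^1\},
\end{equation*}
and for suitable choices $\Gr M_n$ has length one at its generic point.
\end{lemma}
\begin{proof}
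With the obvious lattice and filtration, $\Gr L$ is the coordinate ring of the conormal bundle of $Z$. Since $dt_1=\sum x_i\,d\log x_i$, this bundle is $\{(z,\lambda z)\}$.

The map $\iota_n$ respects lattices and order filtrations, and induces the finite morphism $(x,\eta)\mapsto(x^{p^n},\eta)$ of $T^*X_k$. So we can take $\Gr M_n$ to be the pushforward of $\Gr L$ along this morphism. Its restriction to the conormal bundle is birational onto the image, because $\lambda=\sum\eta_i$ and $z=\eta/\lambda$.
\end{proof}

In particular, these varieties are pairwise distinct, so they do not stabilize as $n\to\infty$ either.

\begin{proposition}
$\cM$ is a simple object of $\cC_X$.
\end{proposition}
\begin{proof}
Suppose that $0\to\cM'\to\cM\to\cM''\to0$ is exact with $\cM'$ and $\cM''$ non-zero. By Bernstein's inequality \cite[Theorem A]{ABW}, there is $i\leq d$ with $\Ext^i(\cM'(X),\Dcap(X))\neq0$. Then $\Ext^i_{E_n}(M'_n,E_n)\neq0$ for all large $n$, and (\ref{grade}) gives $\dim\Ch(M_n')\geq d$. The same holds for $M''_n$.

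Giving $M'_n$ and $M_n''$ the lattices and filtrations induced from $M_n$ yields an exact sequence
\begin{equation*}
0\to\Gr M'_n\to\Gr M_n\to\Gr M''_n\to0.
\end{equation*}
For large $n$, both outer terms are non-zero at the generic point of $\Ch(M_n)$. This contradicts Lemma \ref{Char}.
\end{proof}

\begin{proposition}
If the affinoid subdomain $U\subseteq X$ meets $\Omega_Z$, then $\cM(U)\neq0$.
\end{proposition}
\begin{proof}
Let $w$ be a point of $U\cap\Omega_Z$ with values in a complete algebraically closed field $C$. For each $n$, choose $z\in X(C)$ with $z^{p^n}=w$ and $|t_1(z)|\leq|p|$. Subtracting $t_1(z)$ from the first coordinate gives $z'\in\fZ_K(C)$ with $\|z-z'\|\leq|p|$, and hence $\|z'^{p^n}-w\|\leq|p|^{n+1}$. Since $U(C)$ is open in $C^d$, the affinoid $U_n=\varphi^{-n}U$ meets $\fZ_K$ for all large $n$.

Take $n$ large, and let $\mathcal{B}$ be an affine formal model of $\cO(U)$ which contains the image of $\cA$ and is stable under $p^n\cT$. Then $\cA\otimes_{\phi^n,\cA}\mathcal{B}$ is an affine formal model of $\cO(U_n)$ which is stable under the $\theta_i$, and hence under the $\delta_i$.

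As above, sending $p^n\theta_i$ to $\theta_i$ identifies the left $E_0$-module $G_n$ in (\ref{sections}) with
\begin{equation*}
\cO(U_n)\widehat{\otimes}_AE_0=\Big\{\sum_\alpha a_\alpha\delta^\alpha:\ a_\alpha\in\cO(U_n),\ a_\alpha\to0\Big\},
\end{equation*}
on which vector fields act by the Leibniz rule. Because the $\delta_i$ preserve a formal model, we can define a surjection
\begin{equation*}
G_n\to\cO(U_n\cap\fZ_K),\qquad\sum_\alpha a_\alpha\delta^\alpha\mapsto\sum_{\alpha:\ \alpha_1=0}(-1)^{|\alpha|}\delta^\alpha(a_\alpha)\big|_{\fZ_K}.
\end{equation*}
It kills $t_1G_n$, since $\delta_2,\dots,\delta_d$ commute with $t_1$. For $i\geq2$, it kills $\delta_iG_n$, since the images of the two terms of
\begin{equation*}
\delta_i\cdot a\delta^\alpha=\delta_i(a)\delta^\alpha+a\delta^{\alpha+e_i}
\end{equation*}
cancel. So $L\otimes_{E_0}G_n$ surjects onto $\cO(U_n\cap\fZ_K)\neq0$, and $\cM(U)\neq0$ by (\ref{sections}).
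\end{proof}

This completes the proof of Theorem \ref{Hyperplane}.

\end{document}
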